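\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bo}{\partial M}
\newcommand{\Mint}{M^{\mathrm{int}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}

\title[Non-uniqueness for simple families of curves]{The X-ray transform for a simple family of curves\\ need not be injective in dimensions $n\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integrals of a function, with respect to arc length and with no weight, over a simple family of curves in a domain in $\R^n$. For $n=2$ they determine the function, by a theorem of Mukhometov. We prove that this fails for every $n\ge3$. Any simple family can be changed in a small ball, by a $C^1$ small deformation of its curves, into a smooth simple family whose X-ray transform has a kernel of arbitrarily large dimension.
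\end{abstract}

\maketitle

\section{Introduction}
Let $M\subset\R^n$ be a compact domain diffeomorphic to a ball, and let $\Gamma$ be a simple family of curves in $M$. Thus exactly one curve passes through each point in each direction, and exactly one joins any two points, with smooth dependence; see Definition~\ref{def_simple}. Set
\begin{equation}\label{I}
I_\Gamma f(\gamma)=\int_\gamma f\,\d s,\quad \gamma\in\Gamma,
\end{equation}
where $\d s$ is arc length. The question is whether $I_\Gamma f$ determines $f$. We show that in dimensions $n\ge3$ the answer is negative, even for smooth curves that are $C^1$ close to straight lines.

Mukhometov \cite{Mu1} proved in 1975 that for $n=2$ the answer is positive for every simple family, with a stability estimate. Assylbekov and Dairbekov \cite{AD} extended this to the arc length of a Finsler metric on a surface. In higher dimensions, the energy method of those works applies when the curves are the geodesics of the metric that defines $\d s$, see \cite{BG,Mu2,R}. Frigyik, Stefanov and Uhlmann \cite{FSU} pointed out that the case of an arbitrary simple family in dimension $n\ge3$ was open. They proved that the kernel is finite dimensional, that it is trivial for analytic families, and that injectivity survives $C^2$ small changes of the equation of the curves. Uhlmann and Vasy \cite{UV} for geodesics, and Zhou \cite{Z} for general curves, proved injectivity for $n\ge3$ when $M$ is foliated by strictly convex hypersurfaces. Amar \cite{A} and Lam \cite{L} showed recently that simplicity does not imply the existence of such a foliation. Their examples are Riemannian, so $I_\Gamma$ is still injective for them.

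It is known that a weight in \eqref{I} can destroy injectivity. Boman \cite{B} found a smooth positive weight with this property for the lines in the plane, and Goncharov and Novikov \cite{GN} found continuous ones in all dimensions. A positive weight can always be hidden in the parametrization of the curves. The use of arc length is therefore the essential hypothesis: in the plane, it is what separates Mukhometov's theorem from Boman's example.

Our main observation is that this distinction disappears when $n\ge3$. If the curves are made to oscillate rapidly, their arc length acts as a weight. The difficulty is to do this without creating conjugate points, which in the plane restricts the weights one can get. In higher dimensions, the amplitude of an oscillation in one direction may depend arbitrarily on the slope of the curve in another direction. We use this to produce every weight that is at least~$1$.

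The oscillations are in the spirit of the corrugations of Nash \cite{N} and Kuiper \cite{K}. The function in the kernel is a sum of layers of growing frequency, an idea that comes from \cite{B}, see also \cite{GN}. Here the error made by each layer is removed by moving the curves in the next one.

\section{Statement of the main results}
A family of curves $\Gamma$ in $M$ is given by a smooth map $G:M\times S^{n-1}\to\R^n$ with $G(x,v)\cdot v=0$ and $G(x,-v)=G(x,v)$. Its curves are the maximal solutions of
\[
\ddot\gamma=G(\gamma,\dot\gamma),\qquad |\dot\gamma|=1 .
\]
Since $G$ is even, a curve traversed backwards is again in $\Gamma$. We write $\gamma_{x,v}$ for the solution with initial data $(x,v)$. The points $x$ and $\gamma_{x,v}(t)$, $t>0$, are \emph{conjugate} if the differential of $(t,v)\mapsto\gamma_{x,v}(t)$ is singular there.

\begin{definition}\label{def_simple}
The family $\Gamma$ is \textbf{simple} if $\bo$ is strictly convex with respect to $\Gamma$, every curve reaches $\bo$ in both directions, and there are no conjugate points.
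\end{definition}

Such a family extends to a slightly larger domain $M_1$ with the same properties. For $x\in M$, the map $tv\mapsto\gamma_{x,v}(t)$ is a local homeomorphism from a compact star-shaped domain to $M_1$ that takes boundary to boundary. It is therefore a covering, and hence a bijection. So any two points are joined by a unique curve depending smoothly on them, and $\Gamma$ is simple in the sense of \cite{Mu1,FSU}.

By a \emph{weight} we mean a smooth function $w>0$ on $M\times(\R^n\setminus0)$ with $w(x,cv)=|c|w(x,v)$ for $c\neq0$. The transform
\[
I_{\Gamma,w}f(\gamma)=\int f(\gamma(t))\,w(\gamma(t),\dot\gamma(t))\,\d t
\]
does not depend on the parametrization. We fix a weight $F$ that is a strictly convex norm in $v$, and we set $I_\Gamma=I_{\Gamma,F}$. The choice $F=|v|$ gives \eqref{I}, and any Riemannian or reversible Finsler metric is allowed as well.

We call $\Gamma$ a \emph{modification of $\Gamma_0$ in $U$} if the curves of the two families are in one-to-one correspondence, and corresponding curves coincide outside a fixed compact subset of $U$.

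\begin{theorem}\label{thm_1}
Let $n\ge3$, let $\Gamma_0$ be a simple family in $M$, and let $U\subset\Mint$ be open and non-empty. For any $\delta>0$ and any integer $N\geq1$, there is a smooth simple modification $\Gamma$ of $\Gamma_0$ in $U$ with the following properties.

(a) Each curve of $\Gamma$, suitably parametrized, is $\delta$-close in $C^1$ to the corresponding curve of $\Gamma_0$.

(b) There are $N$ linearly independent functions $f\in C_0^\infty(U)$ with $I_\Gamma f=0$.
\end{theorem}

The second theorem expresses the mechanism behind the first one.

\begin{theorem}\label{thm_2}
Let $n\ge3$, and let $\Gamma_0$ be simple. Let $w\ge F$ be a weight equal to $F$ near $\bo$. For any $f_1,\dots,f_N\in C^\infty(M)$, any $k$ and any $\eps>0$, there is a simple modification $\Gamma$ of $\Gamma_0$ in $\Mint$ such that
\[
\|I_\Gamma f_i-I_{\Gamma_0,w}f_i\|_{C^k}<\eps,\quad i=1,\dots,N.
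\]
\end{theorem}

Here both transforms are regarded as functions of the initial point on $\bo$ and the initial direction.

\medskip
\noindent{\bf Remark.}
By \cite{FSU}, the kernel of $I_\Gamma$ is finite dimensional, and it is trivial if $\Gamma$ and $F$ are analytic. So one cannot take $N=\infty$ in Theorem~\ref{thm_1}, and there are no analytic examples. In the other direction, Theorem~\ref{thm_1} shows that the generic injectivity proved in \cite{FSU} does not extend to all smooth families, even to simple ones with no weight.

\medskip
\noindent\textbf{Example (almost straight lines).}
Let $M$ be the unit ball, let $F=|v|$, and let $\Gamma_0$ be the family of chords. We get a simple family with non-injective $I_\Gamma$, whose curves coincide with the chords outside a small ball and deviate from them by arbitrarily small angles inside it. In this example $C^1$ cannot be replaced by $C^2$. Indeed, if all curves have curvature less than $1$, then the spheres $|x|=r$ are strictly convex, and $I_\Gamma$ is injective by \cite{UV,Z}.

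\section{Deformations of a simple family}\label{sec_3}
Fix a simple family $\Gamma_0$ and a connected open set $U\Subset\Mint$. The oriented curves of $\Gamma_0$ that meet $\Mint$ form a manifold $\cL$ of dimension $2n-2$, parametrized by the inward pointing unit vectors at $\bo$. For $\ell\in\cL$, let $\gamma^0_\ell(t)$, $|t|\le\tau(\ell)$, be that curve, with $t$ the Euclidean arc length from its midpoint. Let $\bar\ell$ be the reversed curve. Set
\[
D=\{(\ell,t);\ \gamma^0_\ell(t)\in U\}.
\]
Then $(\ell,t)\mapsto(\gamma^0,\dot\gamma^0)$ is a diffeomorphism from $D$ to $U\times S^{n-1}$.

A \emph{deformation} is a smooth map $(\ell,t)\mapsto\gamma_\ell(t)$ with the same domain as $\gamma^0$, that is equal to $\gamma^0$ outside a compact subset of $D$, maps $D$ into $U$, and satisfies $\dot\gamma\ne0$ and $\gamma_{\bar\ell}(t)=\gamma_\ell(-t)$. Only a fixed compact set of $\ell$ is affected. We write $I_{\gamma,w}f(\ell)$ for the corresponding transform, and we set
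\[
\dist(\gamma,\gamma^0)=\sup\big(|\gamma-\gamma^0|+|\dot\gamma-\dot\gamma^0|\big).
\]
All functions of $\ell$ that we choose below are taken invariant under $\ell\mapsto\bar\ell$. Those that we solve for are then invariant by uniqueness, and we will not mention this symmetry again.

For $0\ne h\in T_\ell\cL$, let $J=(\partial_\ell\gamma)h$ be the variation field, and set
\[
Z(t)=J(t)\wedge\dot\gamma_\ell(t).
\]
We call the deformation \emph{simple} if each such $Z$ has at most one zero, and $\dot Z\neq0$ at that zero. This condition is not affected by a reparametrization of the curves.

\begin{lemma}\label{lemma_family}
The deformation $\gamma^0$ is simple. The curves of any simple deformation form a simple modification of $\Gamma_0$ in $U$.
\end{lemma}

\begin{proof}
Set $T(\ell,t)=(\gamma,\dot\gamma/|\dot\gamma|)$. A vector $(h,c)$ is in the kernel of $\d T$ if and only if $J+c\dot\gamma=0$ and $(\dot J+c\ddot\gamma)\wedge\dot\gamma=0$. Such a $c$ exists if and only if $Z(t)=\dot Z(t)=0$. Hence $T$ is a local diffeomorphism if and only if no $Z$ has a double zero. In that case, the $h$ with $Z(t_1)=0$ are exactly the variations through curves that pass through $\gamma_\ell(t_1)$. A second zero of $Z$ is then the same thing as a conjugate point. This proves the first statement.

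Let $\gamma$ be simple. Then $T:D\to U\times S^{n-1}$ is a local diffeomorphism that agrees with a diffeomorphism outside a compact set. It is therefore proper, hence a covering, and some points have only one preimage. So $T$ is a diffeomorphism. The curvature vector of the curves is thus a smooth function $G(x,v)$, equal to that of $\Gamma_0$ outside a compact subset of $U$. The endpoints of the curves are unchanged, and there are no conjugate points.
\end{proof}

\begin{lemma}\label{lemma_open}
Let $\gamma$ be simple, and let $\gamma^j$ be deformations. Assume that for some smooth invertible matrices $Q_j(\ell,t)$, we have $Q_j\partial_{\ell,t}\gamma^j\to\partial_{\ell,t}\gamma$ uniformly, together with the first $t$-derivatives. Then $\gamma^j$ is simple for large $j$. In particular, simplicity is an open condition in $C^2$.
\end{lemma}

\begin{proof}
Otherwise there are $\ell_j\to\ell$ and unit vectors $h_j\to h$, along a subsequence, for which $Z_j$ has zeros $t_j\le t_j'$, with $\dot Z_j(t_j)=0$ if $t_j=t_j'$. The same holds for $Q_jJ_j\wedge Q_j\dot\gamma^j$, which tends to $Z$ in $C^1$. So $Z$ has two zeros or a double zero, a contradiction.
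\end{proof}

\subsection{Corrugations}
Single out one of the coordinates, and relabel it as $x_n$. For $v_n\ne0$, write $v=v_n(b,1)$ with $b\in\R^{n-1}$, and abbreviate $w(x,b)=w(x,(b,1))$. Let $e$ be one of $e_1,\dots,e_{n-1}$. Let the \emph{amplitude} $\alpha(x,b,\sigma)\in C_0^\infty(U\times\R^{n-1}\times\R/\Z)$ satisfy
\begin{equation}\label{amp}
\int_0^1\alpha\,\d\sigma=0,\qquad 1+e\cdot\alpha_b>0 .
\end{equation}
There is no restriction on the derivatives of $\alpha$ in the other $b$ directions. With $A=\int_0^\sigma\alpha$, define the corrugated curve by
\[
\cC_\eps\gamma=\gamma+\eps A(\gamma,b,\gamma_n/\eps)\,e,\qquad\text{where } \dot\gamma=\dot\gamma_n(b,1).
\]
Near the points where $\dot\gamma_n=0$, the curve is left unchanged. We have
\begin{equation}\label{vel}
\frac{\d}{\d t}\cC_\eps\gamma=\dot\gamma+\dot\gamma_n\alpha e+\eps\big(A_x\cdot\dot\gamma+A_b\cdot\dot b\big)e .
\end{equation}
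The associated \emph{averaging operator} acts on weights by
\[
Pw(x,b)=\int_0^1w\big(x,b+\alpha(x,b,\sigma)e\big)\,\d\sigma,
\]
with $Pw=w$ near $v_n=0$. We set $|P|=\max|\alpha|$. We say that $P$ is supported in an open set $V$ if $\alpha=0$ for $x$ outside a compact subset of $V$.

\begin{proposition}\label{pr_corr}
Let $\eps_j\to0$, $\eps_j>0$.

(a) If the deformations $\gamma^j$ tend in $C^\infty$ to a simple deformation $\gamma$, then $\cC_{\eps_j}\gamma^j$ is a simple deformation for large $j$.

(b) Let $\gamma^s$ be a deformation depending smoothly on $s\in[-s_0,s_0]$. Let $f\in C^\infty(M)$, and let $w_j\to w$ be weights converging in $C^\infty$. Then
\[
I_{\cC_{\eps_j}\gamma^s,\,w_j}f(\ell)\longrightarrow I_{\gamma^s,Pw}f(\ell)
\]
in $C^\infty$, as functions of $(\ell,s)$.
\end{proposition}

\begin{proof}
(a) The corrugation moves points by $O(\eps_j)$ and does not change $\gamma_n$. So $\cC_{\eps_j}\gamma^j$ is a deformation for large $j$. Suppose that it is not simple along a subsequence. As in Lemma~\ref{lemma_open}, we get $\ell_j\to\ell$, unit vectors $h_j\to h$, and zeros $t_j\le t_j'$ of the corresponding fields $\tilde Z_j$, the zero being double if $t_j=t_j'$. We can assume that $t_j\to t$ and $t_j'\to t'$. Let $Z$ be the field of $\gamma$ corresponding to $(\ell,h)$.

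There are two cases at $(\ell,t)$. If $\dot\gamma_n=0$ there, or if $\gamma_\ell(t)\notin U$, then the corrugation does nothing nearby, and $\tilde Z_j\to Z$ in $C^1$ near $t$. Otherwise, we use $z=x_n$ as a parameter near that point. The curves of $\gamma^j$ become graphs $y=y^j(\ell,z)\in\R^{n-1}$, and the corrugated curves are the graphs of
\[
y^j+\eps_jA\big(y^j,z,\partial_zy^j,z/\eps_j\big)e .
\]
Set $Y_j=(\partial_\ell y^j)h_j$, and let $Y$ be its limit. The zeros of $Z$, with multiplicity, are those of $Y$. The zeros of $\tilde Z_j$ are those of
\[
\tilde Y_j=Y_j+\eps_j\big(A_y\cdot Y_j+A_b\cdot Y_j'\big)e ,
\]
where the prime stands for $\partial_z$. Clearly, $\tilde Y_j\to Y$ uniformly.

In both cases $Z(t)=0$, and in the same way $Z(t')=0$. Since $\gamma$ is simple, $t=t'$ and $\dot Z(t)\neq0$. This excludes the first case. In the second one, $Y_j\to0$ and $Y_j'\to p\ne0$ uniformly on the shrinking interval between the two zeros. On that interval,
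\[
\tilde Y_j'=Y_j'+\big(\alpha_y\cdot Y_j+\alpha_b\cdot Y_j'\big)e+O(\eps_j)=p+(\alpha_b\cdot p)e+o(1).
\]
The mean of $\tilde Y_j'$ over the interval is zero; if the interval is a point, we take the value there. Let $q$ be a limit point of the means of $\alpha_b$. Then $p+(q\cdot p)e=0$, and $1+q\cdot e>0$ by \eqref{amp} and the compactness of $\supp\alpha$. The equation gives $p=ce$ with $c(1+q\cdot e)=0$. Hence $p=0$, a contradiction.

(b) By \eqref{vel}, the transform has the form
\[
\int\Omega_j\big(\ell,s,t,\gamma^s_n/\eps_j,\eps_j\big)\,\d t .
\]
Here $\Omega_j(\ell,s,t,\sigma,\eps)$ is smooth up to $\eps=0$ and periodic in $\sigma$, and it converges in $C^\infty$ as $j\to\infty$. It depends on $\sigma$ only on a compact set on which $\dot\gamma^s_n\ne0$ and $\gamma^s\in U$. Integration by parts in $t$ shows that the non-zero Fourier modes in $\sigma$ contribute $O(\eps_j^\infty)$, with all derivatives in $(\ell,s)$. The zero mode tends to $f(\gamma^s)\,Pw(\gamma^s,\dot\gamma^s)$.
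\end{proof}

\section{The weights produced by corrugations}\label{sec_4}
Condition \eqref{amp} limits how fast the effect of one corrugation can vary with the direction of the curve. The next proposition removes that limitation. It is the only place where we use that $n\ge3$. We divide the slopes into thin strips according to the value of $b_2$, and corrugate along $e_1$ in every other strip only. A preliminary, very small corrugation along $e_2$ decides what fraction of its time a curve spends in those strips.

\begin{proposition}\label{pr_strips}
Let $n\ge3$. Let $P$ be an averaging operator with $e=e_1$, supported in $V$. Let $m(x,b)$ be any smooth function with $0\le m\le1$, and let $w$ be a weight. Then
\[
w+m\,(Pw-w)
\]
is a $C^\infty$ limit of weights $P'P''w$, where $P'$ and $P''$ are averaging operators supported in $V$, with $|P''|\le|P|$ and $|P'|\to0$.
\end{proposition}

\begin{proof}
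Fix a smooth function $\vartheta:\R/\Z\to[0,1]$ that is equal to $0$ on an arc and to $1$ on another arc. Let $\mu_0$, $\mu_1$ be smooth probability densities supported in those two arcs, respectively. With $\alpha$ the amplitude of $P$, and $0<\eta<1$, set
\begin{align*}
W(x,b,\tau)&=\int_0^1w\big(x,b+\vartheta(\tau)\alpha(x,b,\sigma)e_1\big)\,\d\sigma,\\
\mu(x,b,\tau)&=(1-\eta)\big((1-m)\mu_0(\tau)+m\mu_1(\tau)\big)+\eta .
\end{align*}
As $\eta\to0$, the weight $\bar W=\int_0^1W\mu\,\d\tau$ tends to $w+m(Pw-w)$. So it is enough to approximate $\bar W$ for fixed $\eta$.

Let $\Lambda$ be large. Define $P''$ by the vector $e_1$ and the amplitude $\vartheta(\Lambda b_2)\alpha$. This amplitude satisfies \eqref{amp}, because $\vartheta(\Lambda b_2)$ lies in $[0,1]$ and does not depend on $b_1$. We have
\[
P''w(x,b)=W(x,b,\Lambda b_2).
\]

To construct $P'$, let $\sigma\mapsto\Psi(x,b,\sigma)$ be the inverse of a primitive of $\tau\mapsto\mu(x,b,\tau)$. Then $\Psi_\sigma>0$, the function $\psi=\Psi-\sigma$ is periodic, and
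\begin{equation}\label{push}
\int_0^1W\big(x,b,\Psi(x,b,\sigma)\big)\,\d\sigma=\bar W(x,b).
\end{equation}
We choose the constant of integration so that $\psi$ has mean zero in $\sigma$. Take $\zeta\in C_0^\infty(V\times\R^{n-1})$ with $0\le\zeta\le1$, equal to $1$ near the projection of $\supp\alpha$. Set
\[
\beta(x,b,s)=\Lambda^{-1}\zeta(x,b)\big(s+\psi(x,b,\Lambda b_2+s)\big),\qquad |s|\le2\Lambda^{1/2}.
\]
Then $\beta=O(\Lambda^{-1/2})$, and for large $\Lambda$,
\begin{equation}\label{mono}
1+\partial_{b_2}\beta=1-\zeta+\zeta\Psi_\sigma+O(\Lambda^{-1/2})\ge c>0 .
\end{equation}
Let $\nu$ be the distribution of $s=\Lambda^{1/2}s_1+s_2$, where $s_1$ has a fixed even density in $C_0^\infty(-1,1)$, and $s_2$ is independent of $s_1$ and uniform on $[-1/2,1/2]$. Integrating in $s_2$ first, we get $\int\beta\,\d\nu=0$. We claim that
\begin{equation}\label{lim}
\int(P''w)\big(x,b+\beta(x,b,s)e_2\big)\,\d\nu(s)\longrightarrow\bar W\quad\text{in $C^\infty$, as $\Lambda\to\infty$}.
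\end{equation}

The integrand is $W(x,b+\beta e_2,\Lambda b_2+\Lambda\beta)$. Where $\zeta=1$, its last argument equals $\Psi(x,b,\Lambda b_2+s)$. Where $\zeta\ne1$, the function $W(x,b+\beta e_2,\cdot)$ is constant for large $\Lambda$. So in both cases the integrand equals $H(x,b,s/\Lambda,1/\Lambda,\Lambda b_2+s)$, where
\[
H(x,b,p,h,\sigma)=W\big(x,\ b+\zeta\,(p+h\psi(x,b,\sigma))e_2,\ \Psi(x,b,\sigma)\big).
\]
This function is smooth, periodic in $\sigma$, and independent of $\Lambda$. Expand it in a Fourier series in $\sigma$. In the non-zero modes, each integration by parts in $s_1$ gains a factor $\Lambda^{-1/2}$. They therefore contribute $O(\Lambda^{-\infty})$, with all derivatives in $(x,b)$. The zero mode tends to \eqref{push}, since $s/\Lambda\to0$. This proves \eqref{lim}.

Finally, fix $\Lambda$. The measure $\nu$ is a weak limit of images of $\d\sigma$ under smooth maps $s:\R/\Z\to[-2\Lambda^{1/2},2\Lambda^{1/2}]$; one can take smooth approximations of its quantile function. Define $P'$ by the vector $e_2$ and the amplitude
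\[
\beta(x,b,s(\sigma))-\int_0^1\beta(x,b,s(\sigma'))\,\d\sigma' .
\]
Along the approximation, the last term tends to $\int\beta\,\d\nu=0$ in $C^\infty$. So \eqref{amp} eventually holds by \eqref{mono}, we have $|P'|=O(\Lambda^{-1/2})$, and $P'P''w$ tends in $C^\infty$ to the integral in \eqref{lim}.
\end{proof}

\begin{lemma}\label{lemma_chain}
For each $R>0$ there is $\kappa(R)>0$, depending only on $R$ and $F$, with $\kappa(R)\to\infty$ as $R\to\infty$, such that the following holds. Let $V\subset U$ be open, and let $w_*$ be a weight equal to $F$ outside a compact subset of $V$, with
\[
F\le w_*\le(1+2\kappa(R))F .
\]
Then there are weights $F=w_0,w_1,\dots,w_n=w_*$ such that
\[
w_i=w_{i-1}+m_i\,(P_iw_{i-1}-w_{i-1}),
\]
where $P_i$ and $m_i$ are as in Proposition~\ref{pr_strips}, $P_i$ is supported in $V$, and $|P_i|\le R$.
\end{lemma}

\begin{proof}
Let $\chi_1(v),\dots,\chi_n(v)$ be an even partition of unity, homogeneous of order $0$, with $v_i\ne0$ on $\supp\chi_i$. Set
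\[
w_i=F+(\chi_1+\dots+\chi_i)(w_*-F).
\]
In the $i$-th step we single out the coordinate $x_i$, so that $\supp\chi_i$ becomes a compact set of slopes $b$. Define $\kappa(R)$ by
\[
1+3\kappa(R)=\min\frac1{F(x,b)}\int_0^1F\big(x,b+R\cos(2\pi\sigma)e_1\big)\,\d\sigma,
\]
where the minimum is over all $i$, $x\in M$ and $b\in\supp\chi_i$. Then $\kappa(R)>0$ by the strict convexity of $F$, and $\kappa(R)\to\infty$.

Let $P_i$ have amplitude $R\zeta(x)\chi(b)\cos(2\pi\sigma)$. Here $\zeta\in C_0^\infty(V)$ and $\chi\in C_0^\infty(\R^{n-1})$ take values in $[0,1]$, we have $\zeta\chi=1$ on $\supp(w_i-w_{i-1})$, and $R|\nabla\chi|<1$. On that support,
\[
P_iw_{i-1}\ge P_iF\ge(1+3\kappa(R))F>w_i\ge w_{i-1}.
\]
So $m_i=(w_i-w_{i-1})/(P_iw_{i-1}-w_{i-1})$, extended by zero, is smooth and takes values in $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_2}]
Choose $U$ so that $w=F$ outside a compact subset of $U$. Give the transforms the topology of convergence in $C^\infty(\cL)$ on each $f\in C^\infty(M)$. Consider the weights $w'$ such that, for every simple deformation $\gamma$, the transform $I_{\gamma,w'}$ is in the closure of the set of all $I_{\tilde\gamma,F}$ with $\tilde\gamma$ simple. This class contains $F$ and is closed under $C^\infty$ limits. By Proposition~\ref{pr_corr}, it is preserved by all averaging operators. By Proposition~\ref{pr_strips}, and by Lemma~\ref{lemma_chain} with $R$ large, it contains $w$. It remains to take $\gamma=\gamma^0$ and to apply Lemma~\ref{lemma_family}.
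\end{proof}

\section{A kernel for a weight close to $F$}\label{sec_5}
Write $B_r=\{|x|<r\}$. From now on we assume that $U=B_2$. In this section we construct a function $f$ supported in $\bar B_1$ whose integrals vanish for a weight close to $F$. That weight will equal $F$ near $\partial B_1$, where $f$ vanishes to infinite order.

For a deformation $\gamma$ and a function $W(x,v)$, let
\[
E[W](\ell,t)=W_x(\gamma,\dot\gamma)-\frac{\d}{\d t}W_v(\gamma,\dot\gamma)
\]
be the Euler--Lagrange expression. The derivative of $\int W(\gamma,\dot\gamma)\,\d t$ along a compactly supported variation field $X$ is $\int E[W]\cdot X\,\d t$. At a point where $f=0$, we have $E[fF]=F\,\d f-\d f(\dot\gamma)F_v$, and therefore
\begin{equation}\label{EL}
E[fF]\wedge F_v=F\,\d f\wedge F_v\quad\text{where $f=0$}.
\end{equation}
Note also that $F_v\cdot\dot\gamma=F>0$.

\subsection{The curves that graze the unit sphere}
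We first arrange that a single phase function is non-stationary on all curves that barely enter $B_1$.

\begin{lemma}\label{lemma_graze}
For any $\delta>0$, there are a simple deformation $\gamma$ with $\dist(\gamma,\gamma^0)<\delta$, a function $\theta\in C^\infty(\R^n)$, and constants $0<r_0<1$, $c>0$, such that
\begin{equation}\label{nonst}
|\d\theta(\dot\gamma)|\ge c,\qquad|\d\theta\wedge F_v(\gamma,\dot\gamma)|\ge c
\end{equation}
at every point in $\bar B_1$ of every curve that misses $B_{r_0}$.
\end{lemma}

\begin{proof}
There are pairwise disjoint, closed, $\Z^n$-periodic sets $A_1,\dots,A_n\subset\R^n$, each of which meets every segment of length $1$. We construct them one by one, as locally finite unions of spheres. A given unit segment has only finitely many points in $A_1\cup\dots\cup A_{i-1}$. So it crosses transversally some small sphere that is disjoint from those sets, and all nearby segments meet this sphere, too. The unit segments modulo $\Z^n$ form a compact space. Hence finitely many such spheres, with their translates, can serve as $A_i$.

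Choose smooth periodic functions $0\le\psi_i\le1$ with disjoint supports, such that $\psi_i=1$ near $A_i$. Choose smooth even functions $0\le\chi_i\le1$ on $S^{n-1}$, equal to $1$ for $|v_i|\ge1/(2\sqrt n)$ and to $0$ for $|v_i|\le1/(3\sqrt n)$. Let $\zeta\in C_0^\infty(B_2)$ satisfy $0\le\zeta\le1$, and $\zeta=1$ near $\bar B_1$. Let $C_0>0$ be such that $\partial_t^2|\gamma^0|^2\le2C_0$. For small $\eps$, set
\[
a(x,v)=C_0\eps^2\zeta(x)\sum_i\chi_i(v)\psi_i(x/\eps),\qquad\Phi(x,v)=(1-a(x,v))x,
\]
and let $\gamma=\Phi(\gamma^0,\dot\gamma^0)$. Then $\dist(\gamma,\gamma^0)=O(\eps)$. Along the curves, $\Phi_x=\Id+O(\eps)$ has $t$-derivative $O(1)$, and $\Phi_v=O(\eps^2)$ has $t$-derivative $O(\eps)$. By Lemma~\ref{lemma_open} with $Q=\Phi_x^{-1}$, the deformation $\gamma$ is simple for small $\eps$.

Call $(\ell,t)$ \emph{grazing} if $\gamma_\ell$ misses $B_1$ and $|\gamma_\ell(t)|=1$. The grazing points form a compact set, and we claim that $a>0$ on it. Suppose that $a=0$ at such a point, so that $|\gamma^0_\ell(t)|=1$. On an interval of length $\eps$ on one side of $t$, we then have $|\gamma_\ell^0|^2\le1+C_0\eps^2$. On that interval, $\chi_i(\dot\gamma^0)=1$ for some $i$. The arc $\gamma_\ell^0/\eps$ is $O(\eps)$ close to a unit segment, so it contains a point where $\psi_i=1$. At that point,
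\[
|\gamma_\ell|^2\le(1-C_0\eps^2)^2(1+C_0\eps^2)<1,
\]
a contradiction.

Thus at each grazing point there is an $i$ with $\gamma^0\in\eps\supp\psi_i$ and $|\dot\gamma^0_i|\ge1/(3\sqrt n)$. For small $\eps$, the $\eps^{3/2}$-neighborhoods of the sets $\eps\supp\psi_i$ have disjoint closures. Fix such an $\eps$, and let $\theta_0$ be a smooth function equal to $x_i$ on the $i$-th neighborhood. Since $\gamma-\gamma^0=O(\eps^2)$, we get $\d\theta_0(\dot\gamma)=\dot\gamma_i\ne0$ at the grazing points. At those points $x\cdot\dot\gamma=0$, which also implies that $x\wedge F_v\ne0$. So $\theta=\theta_0+C|x|^2$, with $C$ large, satisfies \eqref{nonst} there with some constant $2c$. If \eqref{nonst} failed for a sequence $r_0\to1$, a limit point would be grazing, which is impossible.
\end{proof}

\subsection{The boundary layer}
Below, $f^\pm=\max(\pm f,0)$, and $I=I_{\gamma,F}$.

\begin{lemma}\label{lemma_layer}
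For any $\delta,\kappa>0$, there are a simple deformation $\gamma$ with $\dist(\gamma,\gamma^0)<\delta$, radii $0<r_0<r_1<r<1$, and a smooth function $f_1$, supported in $\bar B_1\setminus\bar B_{r_1}$ and vanishing near $\partial B_r$, with the following properties.

(a) If $\gamma_\ell$ misses $B_{r_1}$, then $If_1(\ell)=0$.

(b) If $\gamma_\ell$ misses $B_{r_0}$ and meets $\bar B_{r_1}$, then $|If_1(\ell)|<\kappa\,I(1_{B_r}f_1^\pm)(\ell)$ for both signs.

(c) If $\gamma_\ell$ misses $B_{r_0}$ and meets $\bar B_r$, then it contains a point where $f_1=0$ and $\d f_1\wedge F_v\ne0$.
\end{lemma}

\begin{proof}
Start with $\gamma$, $\theta$, $r_0$ from Lemma~\ref{lemma_graze}, and fix $r_1\in(r_0,1)$. Let $\eta\in C^\infty(\cL)$, $0\le\eta\le1$, be equal to $1$ on the curves that miss $B_{r_1}$, and to $0$ near the set of those that meet $\bar B_{r_0}$. Fix $\chi\in C_0^\infty(0,1)$, equal to $1$ on $[1/3,2/3]$. With $\rho_k=1-1/k$, set
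\[
g_k(x)=\chi\big(k(k+1)(|x|-\rho_k)\big)\cos\big(2^k\theta(x)\big),\qquad f_1=\sum_{k\ge k_0}e^{-k^2}g_k ,
\]
where $k_0$ is large. The functions $g_k$ are supported in the disjoint shells $S_k=\{\rho_k<|x|<\rho_{k+1}\}$, and $f_1$ is smooth. We take $r=\rho_{k_0+1}$.

Call a sequence of functions \emph{moderate} if each of its $C^m$ norms is $O(2^{Ck})$ for some $C=C(m)$. Call it \emph{negligible} if each of those norms is $O(2^{-Ck})$ for all $C$. Set $h_k=Ig_k$. The derivatives of the cutoff in $g_k$ grow only like powers of $k$. By \eqref{nonst} and integration by parts, $h_k$ is negligible on the set of curves that miss $B_{r_0}$.

We cancel $h_{k-1}$ by moving the curves inside $S_k$. Set $E_k=E[g_kF]$, and
\[
H_k(\ell,s)=I_{\gamma+sE_k,F}\,g_k(\ell).
\]
The sequence $E_k$ is moderate, and so is $H_k$ for $|s|\le2^{-C_1k}$, if $C_1$ is large. Let $O_k$ be the open set of curves that miss $\bar B_{r_0}$ and meet $B_{\rho_k}$. Such a curve crosses the middle third of $S_k$ along an arc of length at least $1/(3k(k+1))$. By \eqref{nonst}, for large $k$ that arc contains a zero of $\cos(2^k\theta)$. By \eqref{EL} and \eqref{nonst}, $|E_k|\ge1$ at that zero. Since $E_k$ is moderate, we get
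\[
\partial_sH_k(\ell,0)=\int|E_k|^2\,\d t\ge2^{-C_2k},\qquad\ell\in O_k .
\]
The second derivative $\partial_s^2H_k$ is moderate as well. So for $\ell\in O_k$ and $|y|\le2^{-C_3k}$, the equation $H_k(\ell,s)-H_k(\ell,0)=y$ has a unique small solution $s=\Sigma_k(\ell,y)$. The sequence $\Sigma_k$ is moderate, and $\Sigma_k(\ell,0)=0$. The sequence $e^{2k-1}\eta h_{k-1}$ is negligible, and its $k$-th term has compact support in $O_k$. Therefore
\[
s_k(\ell)=\Sigma_k\big(\ell,-e^{2k-1}\eta h_{k-1}(\ell)\big),
\]
extended by zero, is well defined for large $k$, smooth, and negligible.

Replace $\gamma$ by
\[
\gamma+\sum_{k>k_0}s_kE_k .
\]
The series converges in $C^\infty$, and its sum tends to $0$ as $k_0\to\infty$. For large $k_0$, the new deformation is thus simple, and its distance to $\gamma^0$ is less than $\delta$. The $k$-th term moves only points of $\supp g_k$, and it keeps them in $S_k$. So the parts of the curves in $\bar B_r$ do not change, and the new integral of $g_k$, $k>k_0$, is $H_k(\ell,s_k(\ell))$. For the new deformation we get
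\begin{equation}\label{tel}
If_1=\sum_{k\ge k_0}e^{-k^2}h_k-\eta\sum_{k>k_0}e^{-(k-1)^2}h_{k-1}=(1-\eta)\sum_{k\ge k_0}e^{-k^2}h_k .
\end{equation}
This proves (a).

On the curves in (b), \eqref{tel} is $O(e^{-k_0^2}2^{-k_0})$. Those curves cross $S_{k_0}$, so \eqref{nonst} gives $I(1_{B_r}f_1^\pm)\ge c'k_0^{-2}e^{-k_0^2}$ with $c'>0$ independent of $k_0$. This proves (b) for large $k_0$. Finally, \eqref{nonst} holds for the new deformation with $c/2$. A curve as in (c) therefore passes through a zero of $\cos(2^{k_0+1}\theta)$ in the middle third of $S_{k_0+1}$, and $\d f_1\wedge F_v\neq0$ there.
\end{proof}

\subsection{The remaining curves}

\begin{proposition}\label{pr_weight}
For any $\delta,\kappa>0$, there are a simple deformation $\gamma$ with $\dist(\gamma,\gamma^0)<\delta$, a smooth $f\ne0$ supported in $\bar B_1$, a radius $r<1$, and a weight $w_*$, such that:

(a) $F\le w_*\le(1+2\kappa)F$, and $w_*=F$ outside a compact subset of $B_r$;

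(b) $I_{\gamma,w_*}f=0$;

(c) $E[fw_*]$ does not vanish identically on any curve that meets $\bar B_r$.
\end{proposition}

\begin{proof}
Take $\gamma$, $r_0$, $r_1$, $r$ and $f_1$ from Lemma~\ref{lemma_layer}. We first find a polynomial $\varphi$ such that, on each curve, the zeros of $\d\varphi(\dot\gamma)$ and of $\d\varphi\wedge F_v$ in $U$ are isolated.

Let $\mathcal P$ be the space of polynomials of degree at most $2n$. For $(\ell,t)\in D$, consider the linear map that sends $\varphi\in\mathcal P$ to the $t$-derivatives of $\d\varphi(\dot\gamma)$ of orders $0,\dots,2n-1$. Consider also the same map for $\d\varphi\wedge F_v$. Both have rank at least $2n$. Indeed, let $p$, $q$ be non-zero affine functions that vanish at $\gamma_\ell(t)$, with $\d p(\dot\gamma)\ne0$ and $\d q(\dot\gamma)=0$ there. Then $\d q\wedge F_v\neq0$. For $0\le i\le 2n-1$, the first expression vanishes to order exactly $i$ when $\varphi=p^{i+1}$, and the second one does when $\varphi=p^iq$. The pairs $((\ell,t),\varphi)$ for which one of the two maps vanishes are thus contained in countably many submanifolds of $D\times\mathcal P$ of codimension $2n$. Since $\dim D=2n-1$, their projection to $\mathcal P$ has measure zero. Any $\varphi$ outside that projection will do.

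Let $\chi_0\in C_0^\infty(B_{r_1})$ be non-negative and equal to $1$ near $\bar B_{r_0}$. Set
\[
f=f_0+\sigma f_1,\qquad f_0=\chi_0\cos(\Lambda\varphi).
\]
We have $I(\chi_0e^{\mathrm i\Lambda\varphi})\to0$ uniformly, as $\Lambda\to\infty$. To see this near a given curve, remove short intervals around its finitely many stationary points and integrate by parts; then use compactness. Hence $If_0\to0$, and $I|f_0|\ge I(\chi_0\cos^2\Lambda\varphi)\to\frac12I\chi_0$. It follows that $If_0^\pm\ge c_1>0$ on the curves that meet $\bar B_{r_0}$, for all large $\Lambda$.

Fix $\sigma>0$ with $\sigma\sup|If_1|<\kappa c_1/2$. Let $\cL_1$ be the compact set of curves that meet $\bar B_{r_1}$. For large $\Lambda$,
\begin{equation}\label{small}
|If|<\kappa\,I(1_{B_r}f^\pm)\quad\text{on $\cL_1$}.
\end{equation}
For the curves that meet $\bar B_{r_0}$, this follows from the choice of $\sigma$. The curves in $\cL_1$ that miss $B_{r_0}$ form a compact set, and for them it follows from Lemma~\ref{lemma_layer}(b). Outside $\cL_1$ we have $If=0$, by Lemma~\ref{lemma_layer}(a).

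Each curve that meets $\bar B_{r_0}$ has an arc in the interior of $\{\chi_0=1\}$ on which $\d\varphi(\dot\gamma)\ne0$ and $\d\varphi\wedge F_v\ne0$. By compactness, for large $\Lambda$ each of those curves contains a point where
\begin{equation}\label{zero}
f=0,\qquad\d f\wedge F_v\ne0 .
\end{equation}
By Lemma~\ref{lemma_layer}(c), so does every other curve that meets $\bar B_r$. We fix such a $\Lambda$.

By \eqref{small}, we can choose $\psi_\pm\in C_0^\infty(B_r\cap\{\pm f>0\})$ with $0\le\psi_\pm\le1$, such that the functions $p_\pm=I(\psi_\pm|f|)$ satisfy $|If|<\kappa p_\pm$ on $\cL_1$. Using a partition of unity, choose $q\in C^\infty(\cL)$, with compact support in $\{p_+p_->0\}$, such that $|If|\le q\le\kappa p_\pm$ everywhere. Set
\[
a_+=\frac{q-If}{p_+},\qquad a_-=\frac q{p_-},\qquad w_*=\big(1+a_+(\ell)\psi_+(x)+a_-(\ell)\psi_-(x)\big)F .
\]
Here $a_\pm$ are extended by zero, and $\ell=\ell(x,v)$ is the curve through $x$ in the direction $v$, see Lemma~\ref{lemma_family}. We have $0\le a_\pm\le2\kappa$, and $\psi_\pm$ have disjoint supports, which gives (a). Next,
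\[
I_{\gamma,w_*}f=If+a_+p_+-a_-p_-=0 .
\]
Finally, $w_*=F$ near the zeros of $f$. So (c) follows from \eqref{EL} and \eqref{zero}.
\end{proof}

\section{Removing the weight}\label{sec_6}
The corrugations reproduce a weight only approximately. In this section we correct the error after each of them, and prove Theorem~\ref{thm_1}.

Fix a smooth $f$ supported in $\bar B_1$, and $r<1$. Let $\mathcal W$ be the set of weights equal to $F$ for $|x|\ge r$, with the $C^\infty$ topology. Let $\cB(\delta)$ be the set of those $w\in\mathcal W$ for which there is a simple deformation $\gamma$ such that
\begin{itemize}
\item[(i)] $\dist(\gamma,\gamma^0)<\delta$;
\item[(ii)] $I_{\gamma,w}f=0$;
\item[(iii)] $E[fw]$ does not vanish identically on any curve that meets $\bar B_r$.
\end{itemize}

\begin{proposition}\label{pr_exact}
Let $\delta\le1$, and let $P$ be an averaging operator supported in $B_r$. If $w\in\mathcal W$ and $Pw\in\cB(\delta)$, then $w$ is an interior point of $\cB(\delta+2|P|)$. In particular, $\cB(\delta)$ is open in $\mathcal W$.
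\end{proposition}

\begin{proof}
The last statement is the case $\alpha=0$. Let $w_j\to w$ in $\mathcal W$, and let $\eps_j=1/j$. It is enough to show that $w_j\in\cB(\delta+2|P|)$ for large $j$.

Let $\gamma$ satisfy (i)--(iii) for $Pw$. Let $\cL_0$ be the compact set of those $\ell$ for which $\gamma_\ell$ meets $\bar B_r$. Set $E=E[fPw]$, and $\gamma^s=\gamma+sE$. For small $s$, this is a deformation, since $E=0$ where $\gamma\notin\bar B_1$. By Proposition~\ref{pr_corr}(b),
\[
H_j(\ell,s):=I_{\cC_{\eps_j}\gamma^s,\,w_j}f(\ell)\longrightarrow H(\ell,s):=I_{\gamma^s,Pw}f(\ell)\quad\text{in $C^\infty$}.
\]
We have $H(\ell,0)=0$, and $\partial_sH(\ell,0)=\int|E|^2\,\d t>0$ on $\cL_0$. Choose a relatively compact neighborhood $O$ of $\cL_0$, and $s_0>0$, so that $\partial_sH>0$ on $\bar O\times[-s_0,s_0]$. For large $j$ and $\ell\in O$, the equation $H_j(\ell,s)=0$ has a unique solution $s=s_j(\ell)$ in $[-s_0,s_0]$. By the implicit function theorem, $s_j\to0$ in $C^\infty$.

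If $\ell\notin\cL_0$, then the corrugation does not change $\gamma_\ell$, and $w_j=F=Pw$ along it. Hence $H_j(\ell,0)=0$. So $s_j=0$ on $O\setminus\cL_0$, and we extend $s_j$ by zero to $\cL$. Set
\[
\tilde\gamma^j=\cC_{\eps_j}\big(\gamma+s_j(\ell)E\big).
\]
By Proposition~\ref{pr_corr}(a), this is a simple deformation for large $j$. The corrugation acts on each curve separately, so the transform of $f$ with weight $w_j$ is $H_j(\ell,s_j(\ell))=0$. This is (ii). Since $|\dot\gamma|\le2$, formula \eqref{vel} gives
\[
\dist(\tilde\gamma^j,\gamma^0)\le\dist(\gamma,\gamma^0)+2|P|+o(1),
\]
which is (i) with $\delta+2|P|$. Finally, if $\tilde\gamma^j_\ell$ meets $\bar B_r$, then $\ell\in\cL_0$, and $\partial_sH_j(\ell,s_j(\ell))>0$. So the integral of $fw_j$ has a non-zero derivative along a compactly supported variation of that curve. This is (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_1}]
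Consider first $N=1$. After shrinking $U$, and after a translation and a dilation of the coordinates, we can assume that $U=B_2\Subset\Mint$. We can also assume that $\delta\le1$. Set $R=\delta/(4n+1)$.

Apply Proposition~\ref{pr_weight} with $R$ in place of $\delta$, and with $\kappa=\kappa(R)$ from Lemma~\ref{lemma_chain}. We get $f\ne0$, a radius $r$, and a weight $w_*\in\cB(R)$. Let $F=w_0,\dots,w_n=w_*$ be the weights given by Lemma~\ref{lemma_chain} with $V=B_r$.

Assume that $w_i\in\cB(\delta')$, where $\delta'+4R\le1$. The set $\cB(\delta')$ is open. By Proposition~\ref{pr_strips}, it therefore contains a weight $P'P''w_{i-1}$, where $P'$ and $P''$ are supported in $B_r$, and $|P'|,|P''|\le R$. Applying Proposition~\ref{pr_exact} twice, we get
\[
P''w_{i-1}\in\cB(\delta'+2R),\qquad w_{i-1}\in\cB(\delta'+4R).
\]
After $n$ such steps, we obtain $F\in\cB((4n+1)R)=\cB(\delta)$. Thus there is a simple deformation $\gamma$ with $\dist(\gamma,\gamma^0)<\delta$ and $I_{\gamma,F}f=0$. By Lemma~\ref{lemma_family}, its curves form the required family.

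For general $N$, apply this successively in $N$ disjoint balls contained in $U$, each time with a sufficiently small $\delta$. A modification in one ball does not change the parts of the curves in the other balls, so the functions obtained earlier stay in the kernel. The $N$ functions have disjoint supports, and they are therefore linearly independent.
\end{proof}

\end{document}
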